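\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremK}{Theorem (Karlin)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\dt}{\text{\rm d}t}
\newcommand{\dy}{\text{\rm d}y}
\numberwithin{equation}{section}

\begin{document}

\title{The Landau--Kolmogorov problem on a finite interval: a proof of Karlin's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{41A17, 41A44, 26D10, 41A15}
\keywords{Landau--Kolmogorov inequality, Karlin's conjecture, extremal problem, perfect spline, Markov inequality}

\begin{abstract}
We solve the Landau--Kolmogorov problem on a finite interval in the uniform norm. Given bounds for a function and for its $n$th derivative, every intermediate derivative is maximized by a Zolotarev perfect spline, and the maximal value can be attained only at an endpoint. This proves a conjecture made by Karlin in 1976, for all orders and all values of the bounds. The proof is elementary and gives V.~Markov's inequality as a limiting case.
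\end{abstract}

\maketitle

\section{Introduction}

This note is concerned with sharp bounds for the intermediate derivatives of a function on a finite interval. Throughout, $n\geq 2$ is an integer, $I=[-1,1]$, and $\|\cdot\|$ is the norm of $L^\infty(I)$. We write $W^n$ for the space of real functions on $I$ whose derivative of order $n-1$ is Lipschitz, and $T_n$ for the Chebyshev polynomial of degree $n$. A \emph{perfect spline} of degree $n$ with knots $\xi_1<\dots<\xi_r$ is a piecewise polynomial in $C^{n-1}(\R)$ whose $n$th derivative has constant nonzero modulus and changes sign exactly at the knots. The case $r=0$ is allowed.

\subsection{The Landau--Kolmogorov problem}
Chirre, Dimitrov, Quesada-Herrera and Sousa \cite{CDQS} obtained sharp inequalities between an entire function of exponential type and its derivatives, and compared them with classical ones of Landau, of Hardy and Littlewood, and of Duffin and Schaeffer. We take up the question behind Landau's inequality: how large can $f^{(k)}$ be on an interval on which $f$ and $f^{(n)}$ obey given uniform bounds?

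For $n=2$ this goes back to Landau \cite{Landau} and Hadamard \cite{Had}. Kolmogorov \cite{Kol} answered it for all $n$ and $k$ on the real line, and Schoenberg and Cavaretta \cite{SC} did so on the half-line. In both cases the extremal function is an equioscillating perfect spline. The remaining case is that of a finite interval. By scaling, the problem there is to find
\begin{equation*}
\M_k(\sigma)=\sup_{f\in\F_\sigma}\big\|f^{(k)}\big\|,\qquad 1\leq k\leq n-1,\quad \sigma>0,
\end{equation*}
where the family $\F_\sigma$ consists of the functions $f\in W^n$ with $\|f\|\leq 1$ and $\|f^{(n)}\|\leq\sigma$. Translations are no longer available, so one must also find where in $I$ the derivative is largest. Already for $\sigma=0$ the answer is V.~Markov's inequality \cite{Markov}, whose history is told in \cite{Sh12}.

\subsection{Karlin's conjecture}
The candidate for the extremal function comes from the following existence theorem \cite{Karlin}; see also \cite{Pinkus}. It is the only result from the literature on which our main proof depends.

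\begin{theoremK}
For every $\sigma>0$ there is a perfect spline $Z=Z_\sigma$ of degree $n$, with some number $r\geq0$ of knots, all of them in $(-1,1)$, and there are points $-1\leq t_1<\dots<t_{n+r}\leq 1$, such that
\begin{equation}\label{eq:Z}
\|Z\|=1,\qquad Z^{(n)}(1)=\sigma,\qquad Z(t_i)=(-1)^{n+r-i}\quad\text{for }1\leq i\leq n+r.
\end{equation}
\end{theoremK}

One calls $Z_\sigma$ the \emph{Zolotarev spline}. It equals $T_n$ when $\sigma=\sigma_n:=2^{n-1}n!$, and it is a Zolotarev polynomial when $\sigma<\sigma_n$. Karlin showed that $Z_\sigma$ maximizes $|f^{(k)}(1)|$ over $\F_\sigma$, and he conjectured that it also maximizes $\|f^{(k)}\|$.

The conjecture was confirmed for $n=2$ by Chui and Smith \cite{CS} and for $n=3$ by Sato \cite{Sato}; for $n=4$ see Naidenov \cite{Nai} and the references there. Pinkus \cite{Pinkus} described the extremal functions for $|f^{(k)}(x)|$ at a fixed point $x$. Eriksson \cite{Er} proved the conjecture for $\sigma=\sigma_n$. The strongest results known to us are those of Shadrin \cite{Sh}, who settled the polynomial range $\sigma\leq\sigma_n$ and, for $\sigma>\sigma_n$, the cases $k=1,2$ and finitely many further pairs $(n,k)$. Our main result is the full conjecture.

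\begin{theorem}\label{thm:main}
Let $n\geq2$ and $\sigma>0$.
\begin{itemize}
\item[(a)] For $1\leq k\leq n-1$ we have $\M_k(\sigma)=Z_\sigma^{(k)}(1)$.
\item[(b)] If $f\in\F_\sigma$, $1\leq k\leq n-1$ and $-1<x<1$, then $|f^{(k)}(x)|<Z_\sigma^{(k)}(1)$.
\item[(c)] For $0\leq k\leq n-1$ let $\rho_k=Z_\sigma^{(k+1)}(1)/Z_\sigma^{(k)}(1)$. Then the sequence $\rho_k/(n-k)$ is positive and nonincreasing, and the sequence $\rho_k$ is convex.
\end{itemize}
\end{theorem}

Part (c) is proved first, by counting zeros, and part (a) follows from part (b). The approach of \cite{Er,Sh} is to fix $k$ and compare an upper bound at interior points with a lower bound for the endpoint value. We do not estimate that value, and we treat all the derivatives together. Given $f$, we choose the order $k$ for which $\|f^{(k)}\|/Z^{(k)}(1)$ is largest. The neighbouring derivatives of $f$ are then controlled as well, and by part (c) a local Bernstein inequality excludes a maximum of $|f^{(k)}|$ away from the endpoints. Near the endpoints we use a monotone function built from $Z$, which plays a role similar to that of Sonin's ``lid'' in \cite{CDQS}.

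Several ingredients have classical sources. Bounding a derivative at its critical points is an idea of Schur \cite{Schur}, and it is central in \cite{Er,Sh}, where the interval is split at the last critical point of $T_n^{(k)}$. Comparison by means of a forbidden double zero is the method of Kolmogorov \cite{Kol} and of Duffin and Schaeffer \cite{DS}; see \cite{BN} for related zero counting with perfect splines. Lemma~\ref{lem:bern} uses the repeated concavity argument familiar from Lidstone series \cite{Widder}. Selecting the largest normalized derivative is a standard device for quasi-analytic classes \cite{Bang}.

\subsection{Some consequences}
Theorem~\ref{thm:main} gives the sharp inequality on any finite interval, also for complex or vector-valued functions.

\begin{corollary}\label{cor:interval}
Let $f$ be a $C^n$ function on a compact interval of length $2\ell$, with values in a normed space $X$. Suppose that $\|f(x)\|_X\leq M_0$ and $\|f^{(n)}(x)\|_X\leq M_n$ for all $x$, where $M_0,M_n>0$. Then, for $1\leq k\leq n-1$ and all $x$,
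\begin{equation*}
\big\|f^{(k)}(x)\big\|_X\leq \frac{M_0}{\ell^{k}}\,Z_\sigma^{(k)}(1),\qquad \sigma=\frac{\ell^nM_n}{M_0}.
\end{equation*}
\end{corollary}

It also determines all the additive inequalities between the three norms.

\begin{corollary}\label{cor:additive}
Let $1\leq k\leq n-1$ and $C_0,C_1\geq0$. The inequality
$$\big\|f^{(k)}\big\|\leq C_0\|f\|+C_1\big\|f^{(n)}\big\|$$
holds for every $f\in W^n$ if and only if $Z_\sigma^{(k)}(1)\leq C_0+C_1\sigma$ for every $\sigma>0$.
\end{corollary}

Our argument does not use V.~Markov's theorem, so letting $\sigma\to0$ gives another proof of it.

\begin{corollary}[V.~Markov]\label{cor:markov}
If $p$ is a real polynomial of degree at most $n-1$, then $\|p^{(k)}\|\leq T_{n-1}^{(k)}(1)\,\|p\|$ for $1\leq k\leq n-1$.
\end{corollary}

\section{Proof of Theorem \ref{thm:main}: the Zolotarev spline}

Fix $\sigma>0$ and a spline $Z$ as in \eqref{eq:Z}, and put $m=n+r$. The knots divide $\R$ into open intervals $J_0,\dots,J_r$, listed from left to right, and $Z^{(n)}=(-1)^{r-l}\sigma$ on $J_l$. We extend each $f\in\F_\sigma$ to a function in $C^{n-1}(\R)$ by requiring that $f^{(n)}=0$ outside $I$. Zeros are always counted on the whole real line and without multiplicity.

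\subsection{Zeros and endpoint values}

\begin{lemma}\label{lem:zeros}
Let $f\in\F_\sigma$, $\lambda>1$ and $g=\lambda Z-f$.
\begin{itemize}
\item[(i)] For $0\leq i\leq n-1$, the function $g^{(i)}$ has exactly $m-i$ zeros. They lie in $(-\infty,1)$, the function changes sign at each of them, and it is positive to the right of the last one.
\item[(ii)] For $0\leq i\leq n-2$, the zeros of $g^{(i+1)}$ strictly separate those of $g^{(i)}$. In particular, $g^{(i)}$ is negative at the last zero of $g^{(i+1)}$.
\item[(iii)] The function $g^{(n-1)}$ has exactly one zero in each $J_l$.
\end{itemize}
\end{lemma}

\begin{proof}
At $t_1,\dots,t_m$ the function $g$ has the sign of $Z$. Near $\pm\infty$ it is a polynomial with the same leading term as $\lambda Z$. Its sign near $-\infty$ is therefore $(-1)^m$, which is opposite to its sign at $t_1$. Hence $g$ has at least $m$ zeros in $(-\infty,1)$.

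Since $g^{(n)}Z^{(n)}>0$ almost everywhere, $g^{(n-1)}$ is strictly monotone on the closure of each $J_l$. It thus has at most $r+1=m-(n-1)$ zeros, and equality forces (iii). By Rolle's theorem each differentiation loses at most one zero. So $g^{(i)}$ has exactly $m-i$ zeros, and the zeros of $g^{(i+1)}$ are precisely those supplied by Rolle's theorem. This gives the separation, and shows that the zeros of $g^{(i)}$ are simple for $i\leq n-2$. Finally, every $g^{(i)}$ is positive near $+\infty$.
\end{proof}

Taking $f=0$, we see that Lemma~\ref{lem:zeros} applies to $Z$ itself. Let $\omega_i$ be the last zero of $Z^{(i)}$. Then
\begin{equation}\label{eq:omega}
\omega_{n-1}<\omega_{n-2}<\dots<\omega_0<1,\qquad \omega_{n-1}\in J_r.
\end{equation}
In particular, on $(\omega_i,\infty)$ the spline $Z$ is a polynomial and $Z^{(i)},\dots,Z^{(n)}$ are positive. We write
$$B_i=Z^{(i)}(1)>0\quad(0\leq i\leq n),\qquad\text{so that}\qquad \rho_i=B_{i+1}/B_i .$$
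The $m$ zeros of $Z$ found in the proof lie to the left of $t_m$, so $Z$ is strictly increasing on $[t_m,\infty)$. Hence $t_m=1$ and $B_0=1$. Also $B_n=\sigma$.

Applying Lemma~\ref{lem:zeros}(i) to the four functions $\pm f(\pm x)$ and letting $\lambda\to1$, we recover Karlin's endpoint estimate
\begin{equation}\label{eq:end}
\big|f^{(i)}(\pm1)\big|\leq B_i\qquad\text{for } f\in\F_\sigma\text{ and }0\leq i\leq n-1.
\end{equation}

We also need to count the zeros of functions with one continuous derivative fewer at the knots. The following elementary lemma is proved in the Appendix.

\begin{lemma}\label{lem:count}
Let $N\geq2$ and $u\in C^{N-2}(\R)$. Suppose that $u^{(N-1)}$ exists and is Lipschitz on each $J_l$, and that $u^{(N)}Z^{(n)}$ is either positive almost everywhere or negative almost everywhere. Then $u$ has at most $N+r$ zeros.
\end{lemma}

\subsection{Proof of (c)}
For $0\leq i\leq n-1$ put $w_i=Z^{(i)}/Z^{(i+1)}$, so that $w_i(1)=1/\rho_i$.

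\begin{lemma}\label{lem:concave}
For $0\leq i\leq n-2$, the function $w_i$ is concave on $(\omega_{i+1},\infty)$ and satisfies $w_i'\geq 1/(n-i)$ there.
\end{lemma}

\begin{proof}
Let $N=n-i$, and let $L(y)=\alpha y+\beta$ with $\alpha\neq1/N$. The function $u=Z^{(i)}-L\,Z^{(i+1)}$ belongs to $C^{N-2}(\R)$, and $u^{(N)}=(1-\alpha N)Z^{(n)}$ on each $J_l$. By Lemma~\ref{lem:count}, it has at most $m-i$ zeros. At the $m-i-1$ zeros of $Z^{(i+1)}$ it coincides with $Z^{(i)}$, so it alternates in sign at these points. This accounts for $m-i-2$ zeros to the left of $\omega_{i+1}$. Consequently $w_i-L$ has at most two zeros in $(\omega_{i+1},\infty)$.

Suppose that $w_i$ is not concave on this interval. Then the interval contains points $y_0<y_1<y_2$ such that the graph of $w_i$ at $y_1$ lies strictly below its chord over $[y_0,y_2]$. Lowering the chord slightly, and perturbing its slope if necessary, we obtain $L$ as above such that $w_i-L$ has the signs $+,-,+$ at $y_0,y_1,y_2$. Moreover $w_i(y)\to-\infty$ as $y\downarrow\omega_{i+1}$, because $Z^{(i)}(\omega_{i+1})<0$. This gives three zeros, a contradiction.

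Thus $w_i'$ is nonincreasing. It tends to $1/N$ at $+\infty$, since $Z^{(i)}$ is a polynomial of degree $N$ on $J_r$.
\end{proof}

Near the point $1$ we have $w_i'=1-w_i/w_{i+1}$ for $i\leq n-2$. Hence Lemma~\ref{lem:concave} gives $1-\rho_{i+1}/\rho_i\geq1/(n-i)$, that is,
\begin{equation}\label{eq:newton}
\frac{\rho_{i+1}}{n-i-1}\leq\frac{\rho_i}{n-i}\qquad(0\leq i\leq n-2).
\end{equation}
In particular, the $\rho_i$ decrease. For $i\leq n-3$, a second differentiation yields
$$w_i''=\frac{w_i}{w_{i+1}}\left(\frac{w_{i+1}'}{w_{i+1}}-\frac{w_i'}{w_i}\right).$$
Since $w_i''(1)\leq0$ and $w_j'(1)/w_j(1)=\rho_j-\rho_{j+1}$ for $j=i,i+1$, we get
\begin{equation}\label{eq:convex}
\rho_{i+1}-\rho_{i+2}\leq\rho_i-\rho_{i+1}\qquad(0\leq i\leq n-3).
\end{equation}
This proves (c). We shall need one lower bound for these quotients.

\begin{lemma}\label{lem:length}
If $0\leq i\leq n-3$, then $\rho_i\geq3/2$.
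\end{lemma}

\begin{proof}
It suffices to treat $i=n-3$. If $r\geq1$, then $\omega_{n-1}>-1$ by \eqref{eq:omega}. Hence $\rho_{n-1}=1/(1-\omega_{n-1})>1/2$, and \eqref{eq:newton} gives $\rho_{n-3}\geq3\rho_{n-1}>3/2$.

If $r=0$, then $Z$ is a polynomial, and we write $Z^{(n-2)}(y)=\frac{\sigma}{2}y^2+c_1y+c_0$. For $\lambda>1$, the polynomial $\lambda Z(y)+(-1)^nZ(-y)$ has degree $n$ and alternates in sign at $t_1,\dots,t_n$, so all its complex zeros are real. The same is then true of its derivative of order $n-2$, which tends to $\sigma y^2+2c_0$ as $\lambda\to1$. Therefore $c_0\leq0$, and
$$B_{n-2}=\tfrac{\sigma}{2}+c_1+c_0<\sigma+c_1=B_{n-1}.$$
Thus $\rho_{n-2}>1$, and \eqref{eq:newton} gives $\rho_{n-3}\geq\frac32\rho_{n-2}>3/2$.
\end{proof}

\subsection{The lid function}
Let $1\leq k\leq n-3$. On $[\omega_{k+1},1]$ we define
$$\Psi=\frac{\big(Z^{(k+1)}\big)^2}{Z^{(k+2)}}-Z^{(k)}=w_{k+1}Z^{(k+1)}-Z^{(k)}.$$
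We have $\Psi(\omega_{k+1})=-Z^{(k)}(\omega_{k+1})>0$, and $\Psi'=w_{k+1}'Z^{(k+1)}\geq0$ by Lemma~\ref{lem:concave}. So $\Psi$ is positive and nondecreasing. It lies above the critical values of $f^{(k)}$ for every $f\in\F_\sigma$.

\begin{lemma}\label{lem:lid}
Let $1\leq k\leq n-3$, $f\in\F_\sigma$ and $x\in[\omega_{k+1},1]$. If $f^{(k+1)}(x)=0$, then
$$\big|f^{(k)}(x)\big|\leq\Psi(x)\leq\Psi(1)=\left(\frac{\rho_k}{\rho_{k+1}}-1\right)B_k.$$
\end{lemma}

\begin{proof}
Only the first inequality remains to be proved. Put $\alpha=w_{k+1}(x)\geq0$ and $Y=Z-\alpha Z'$. Then $Y^{(k)}(x)=-\Psi(x)$ and $Y^{(k+1)}(x)=0$. Suppose that $|f^{(k)}(x)|=\lambda\Psi(x)$ with $\lambda>1$. After replacing $f$ by $-f$ if necessary, the function $g=\lambda Y-f\in C^{n-2}(\R)$ satisfies
\begin{equation}\label{eq:double}
g^{(k)}(x)=g^{(k+1)}(x)=0.
\end{equation}

For $1\leq i\leq m-1$ we have $Z(t_i)Z'(t_i)\leq0$, because $Z(t_i)^2=1$ and $Z^2\leq1$ immediately to the right of $t_i$. Hence $Y(t_i)Z(t_i)\geq1$, and $g(t_i)$ has the sign $(-1)^{m-i}$. Moreover $g$ has the sign $(-1)^m$ near $-\infty$ and is positive near $+\infty$. So $g$ has at least $m$ zeros, and $g^{(k)}$ has at least $m-k$.

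Choose $m-k$ zeros of $g^{(k)}$, one of which is $x$. Rolle's theorem gives $m-k-1$ zeros of $g^{(k+1)}$ strictly between consecutive chosen zeros, and by \eqref{eq:double} the point $x$ is one more. On the other hand, $g^{(n)}=\lambda Z^{(n)}-f^{(n)}$ almost everywhere. Lemma~\ref{lem:count}, with $N=n-k-1\geq2$, shows that $g^{(k+1)}$ has at most $m-k-1$ zeros. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: interior maxima}

\subsection{A local Bernstein inequality}
A function of exponential type $\rho$ that is bounded by $A$ on $\R$ has derivative at most $A\rho$. The next lemma gives this bound from information on half a period of $\sin\rho t$.

\begin{lemma}\label{lem:bern}
Let $p\geq1$ be an integer, let $A,\rho>0$, and put $\ell=\pi/(2\rho)$. Let $g\in C^{2p}[x-\ell,x+\ell]$ be real. Suppose that $|g^{(2q)}|\leq A\rho^{2q}$ for $0\leq q<p$, and that $g^{(2p)}$ is Lipschitz with constant $\frac12A\rho^{2p+1}$. Then $|g'(x)|<A\rho$.
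\end{lemma}

\begin{proof}
Fix a sign and define, for $0\leq t\leq\ell$ and $0\leq q\leq p$,
$$H(t)=A\sin\rho t\pm\frac{g(x+t)-g(x-t)}{2},\qquad H_q=(-1)^qH^{(2q)}.$$
Then $H_q(0)=0$ for all $q$, and $H_q(\ell)\geq0$ for $q<p$. For $0<t\leq\ell$ we have
$$H_p(t)\geq A\rho^{2p}\left(\sin\rho t-\tfrac12\rho t\right)>0.$$
If $H_{q+1}>0$ on $(0,\ell)$, then $H_q''=-H_{q+1}$ shows that $H_q$ is strictly concave, and so $H_q>0$ on $(0,\ell)$. By descending induction, $H=H_0$ is concave and positive on $(0,\ell)$. As $H(0)=0$, it follows that $0<H'(0)=A\rho\pm g'(x)$.
\end{proof}

\subsection{Proof of (a) and (b)}
Since $Z\in\F_\sigma$, part (a) follows from part (b) by continuity. Suppose that (b) fails for some $f\in\F_\sigma$, and put
$$R=\max_{0\leq i\leq n}\frac{\|f^{(i)}\|}{B_i}\geq1.$$
We claim that $|f^{(k)}(x)|=RB_k$ for some $1\leq k\leq n-1$ and some $x\in(-1,1)$. If $R=1$, this is the assumed failure of (b). If $R>1$, the maximum is attained neither at $i=0$ nor at $i=n$, and \eqref{eq:end} excludes the endpoints. This proves the claim.

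Replacing $f$ by one of the functions $\pm f(\pm y)$, we may assume that $x\geq0$ and $f^{(k)}(x)>0$. The function $F=f/R$ then satisfies
\begin{equation}\label{eq:F}
F^{(k)}(x)=B_k,\qquad \big\|F^{(i)}\big\|\leq B_i\quad(0\leq i\leq n).
\end{equation}
Put $h=1-x>0$, and note that $[x-h,x+h]\subset I$. If $k\leq n-2$, then also $f^{(k+1)}(x)=0$, since $f^{(k)}$ has an interior maximum at $x$. We obtain a contradiction in each of three cases.

\medskip
\noindent\emph{Case 1: $k\leq n-2$ and $\rho_k<2\rho_{k+1}$.}
By \eqref{eq:newton} we have $\rho_{n-2}\geq2\rho_{n-1}$, so in fact $k\leq n-3$. If $x\geq\omega_{k+1}$, Lemma~\ref{lem:lid} gives $RB_k=f^{(k)}(x)<B_k$, which is impossible. Hence $x<\omega_{k+1}$.

On $[\omega_{k+1},1]$ the function $Z^{(k+1)}$ is convex, and it vanishes at the left endpoint, where $Z^{(k)}$ is negative. Therefore
$$B_k<\int_{\omega_{k+1}}^1Z^{(k+1)}(y)\,\dy\leq\frac{1-\omega_{k+1}}{2}\,B_{k+1},$$
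and so
\begin{equation}\label{eq:room}
h>1-\omega_{k+1}>\frac{2}{\rho_k}>\frac{\pi}{2\rho_{k-1}}.
\end{equation}

We apply Lemma~\ref{lem:bern} with
$$g=F^{(k-1)},\qquad A=B_{k-1},\qquad\rho=\rho_{k-1},\qquad p=\lfloor(n-k)/2\rfloor\geq1.$$
By \eqref{eq:room}, the interval in that lemma is contained in $I$. By \eqref{eq:F} and the monotonicity of the $\rho_i$,
$$\big\|g^{(j)}\big\|\leq B_{k-1+j}=A\,\rho_{k-1}\cdots\rho_{k+j-2}\leq A\rho^j\qquad(0\leq j\leq2p+1).$$
When $j=2p+1$, the last factor has index $k+2p-1\geq n-2$. By \eqref{eq:newton}, it is at most
$$\rho_{n-2}\leq\frac{2\rho}{n-k+1}\leq\frac{\rho}{2}.$$
So $\|g^{(2p+1)}\|\leq\frac12A\rho^{2p+1}$. Lemma~\ref{lem:bern} now gives $F^{(k)}(x)<A\rho=B_k$, contrary to \eqref{eq:F}.

\medskip
\noindent\emph{Case 2: $k\leq n-2$ and $\rho_k\geq2\rho_{k+1}$.}
By \eqref{eq:convex} we have $\rho_{k-1}\geq2\rho_k-\rho_{k+1}\geq\frac32\rho_k$, whence
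\begin{equation}\label{eq:29}
\frac{\rho_k\,\rho_{k+1}}{\rho_{k-1}^2}\leq\frac12\cdot\frac49=\frac29.
\end{equation}
Put $a=3/\rho_{k-1}$. Lemma~\ref{lem:length} gives $a\leq2$, so we can choose $a_1,a_2>0$ with $a_1+a_2=a$ and $[x-a_1,x+a_2]\subset I$. Since $F^{(k+1)}(x)=0$, Taylor's formula and \eqref{eq:F} give
$$F^{(k)}(y)\geq B_k-\tfrac12B_{k+2}(y-x)^2\qquad(y\in I).$$
We integrate this over $[x-a_1,x+a_2]$, and use $\|F^{(k-1)}\|\leq B_{k-1}$ and $a_1^3+a_2^3<a^3$. The result is
$$2B_{k-1}\geq\int_{x-a_1}^{x+a_2}F^{(k)}(y)\,\dy>aB_k-\frac{a^3}{6}B_{k+2}=B_{k-1}\left(3-\frac92\cdot\frac{\rho_k\,\rho_{k+1}}{\rho_{k-1}^2}\right).$$
By \eqref{eq:29} the right-hand side is at least $2B_{k-1}$, a contradiction.

\medskip
\noindent\emph{Case 3: $k=n-1$.}
Put $d=1-\omega_{n-2}$. By \eqref{eq:omega}, we have $Z^{(n-1)}(1-t)=B_{n-1}-\sigma t>0$ for $0\leq t\leq d$, and hence
$$B_{n-2}=\int_0^d(B_{n-1}-\sigma t)\,\dt.$$
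If $h>d$, choose $\ell$ with $d<\ell\leq h$ and $\sigma\ell\leq B_{n-1}$. Then \eqref{eq:F} gives
$$2B_{n-2}\geq\int_{x-\ell}^{x+\ell}F^{(n-1)}(y)\,\dy\geq2\int_0^\ell(B_{n-1}-\sigma t)\,\dt>2B_{n-2},$$
which is absurd. So $h\leq d$, that is, $x\geq\omega_{n-2}$.

Let $\psi=Z^{(n-2)}-f^{(n-2)}$. We have $\psi''\leq2\sigma$ almost everywhere, and
$$\psi'(x)=B_{n-1}-\sigma h-RB_{n-1}\leq-\sigma h.$$
Together with \eqref{eq:end}, this yields
$$0\leq\psi(1)\leq\psi(x)+h\,\psi'(x)+\sigma h^2\leq\psi(x).$$
Now put $\lambda=f^{(n-1)}(x)/Z^{(n-1)}(x)=RB_{n-1}/(B_{n-1}-\sigma h)>1$ and $g=\lambda Z-f$. Then $g^{(n-1)}(x)=0$. As $x\in J_r$, Lemma~\ref{lem:zeros}(iii) shows that $x$ is the last zero of $g^{(n-1)}$. However,
$$g^{(n-2)}(x)=(\lambda-1)Z^{(n-2)}(x)+\psi(x)\geq0,$$
contrary to Lemma~\ref{lem:zeros}(ii). The proof of Theorem~\ref{thm:main} is complete. \qed

\section{Proofs of the corollaries}

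\begin{proof}[Proof of Corollary \ref{cor:interval}]
Let $c$ be the midpoint of the interval. For each real-linear functional $\Lambda:X\to\R$ of norm at most one, the function $y\mapsto\Lambda\big(f(c+\ell y)\big)/M_0$ belongs to $\F_\sigma$. Apply Theorem~\ref{thm:main}(a) and take the supremum over $\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:additive}]
For necessity take $f=Z_\sigma$. For sufficiency we may assume that $\|f\|=1$. For every $\sigma>\|f^{(n)}\|$, Theorem~\ref{thm:main}(a) gives $\|f^{(k)}\|\leq C_0+C_1\sigma$. Now let $\sigma\downarrow\|f^{(n)}\|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:markov}]
Consider Lagrange interpolation at the $n$ extremal points of $T_{n-1}$ in $I$. The fundamental polynomials have all their zeros in $I$, and their leading coefficients alternate in sign. So their $k$th derivatives at $1$ alternate in sign in the same way, and $q^{(k)}(1)\leq T_{n-1}^{(k)}(1)\|q\|$ for every real polynomial $q$ of degree at most $n-1$.

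Take for $q$ the Taylor polynomial of $Z_\sigma$ of degree $n-1$ at the point $1$, which satisfies $\|q\|\leq1+2^n\sigma/n!$. If $\|p\|=1$, then $p\in\F_\sigma$ for every $\sigma>0$, and Theorem~\ref{thm:main}(a) gives
$$\big\|p^{(k)}\big\|\leq Z_\sigma^{(k)}(1)=q^{(k)}(1)\leq\left(1+\frac{2^n\sigma}{n!}\right)T_{n-1}^{(k)}(1).$$
It remains to let $\sigma\to0$.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:count}]
By Rolle's theorem, it suffices to show that $v=u^{(N-2)}$ has at most $r+2$ zeros. The distributional derivative $\nu=v''$ is a locally finite signed measure. It is alternately positive and negative on $J_0,\dots,J_r$, and it may have a point mass at each knot. Attach each knot to the adjacent interval whose sign agrees with that of its mass, choosing either one if the mass is zero. This divides $\R$ into $r+1$ consecutive blocks, on each of which $\nu$ has one sign.

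Suppose that $v$ has $r+3$ zeros. Since $v$ is not constant on any interval, $v'$ takes both signs in each of the $r+2$ gaps between them. Hence there are points $y_0<\dots<y_{r+2}$, none of them a knot, at which $v'$ strictly alternates in sign. The $r+2$ numbers
$$\nu\big((y_{j-1},y_j)\big)=v'(y_j)-v'(y_{j-1}),\qquad1\leq j\leq r+2,$$
then alternate in sign as well. Each interval $(y_{j-1},y_j)$ meets a block of the corresponding sign, and these blocks move strictly to the right as $j$ increases. This requires $r+2$ blocks, a contradiction.
\end{proof}

\end{document}
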